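\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,latexsym}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\St}{\operatorname{St}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Zeta functions of rational convex cones at all integer points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper, we study the zeta function of a rational convex cone at arbitrary integer points. Take such a cone $C\subset\R^m$, rational linear forms $l_1,\dots,l_n$ with positive values on its interior $C^0$, and a character $\chi$ of $\Z^m$ that is bounded on $C$. The zeta function is
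$$
Z_C(\sigma_1,\dots,\sigma_n)=\sum_{x\in C^0\cap\Z^m}
\frac{\chi(x)}{l_1(x)^{\sigma_1}\cdots l_n(x)^{\sigma_n}}.
$$
Terasoma \cite{T} proved that $Z_C(k)$ is a $\Q^{ab}$-linear combination of cyclotomic multiple zeta values under three hypotheses: the $k_i$ are positive integers, the series converges absolutely at $k$, and $\chi$ has finite order.

Our main theorem replaces these by the single condition $k\in\Z^n$. It applies to the meromorphic continuation of $Z_C$, and it includes the poles. After a Gamma factor is inserted, the constant term and the polar coefficients of the iterated Laurent expansion at $k$ are linear combinations of values of multiple polylogarithms, of bounded weight and depth. The arguments of these polylogarithms are roots of values of $\chi$, so for $\chi$ of finite order we again get cyclotomic multiple zeta values. The theorem covers the value at every integer point where $Z_C$ is holomorphic, and it covers conditionally convergent sums. It extends to rational polyhedra and affine forms.

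We give two applications. The polar coefficients show that every convergent iterated integral over $[0,1]$ with rational singularities is a linear combination of cyclotomic multiple zeta values. An example is $\Li_k(x)$ for rational $x$ with $|x|<1$. The method also proves the conjecture of Charlton, Radchenko and Rudenko \cite[\S1.1]{CRR} on lattice Aomoto polylogarithms.

The continuation of such series goes back to Shintani \cite{S}; see \cite{M} for several variables. Points with all $k_i\leq0$ are treated in \cite{S} and \cite{dC}. For the cone and the forms that define multiple zeta functions, see \cite{AET} for iterated limits at such points, and \cite{MOW}, \cite{MS} for expansions at general integer points. For convergent sums with characters of infinite order, Anzai and Sumino \cite{AS} gave an algorithm that reduces them to nested sums. Subdivisions of cones and partial fractions are studied together in \cite{GPZ}. Special cases of the statement on iterated integrals are obtained in \cite{Au} by changes of variable. We do not address the least possible modulus of the cyclotomic values, which is the subject of the conjectures of Dupont and Panzer recorded in \cite{Z}.

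The argument runs as follows. After stating the results, we use Mellin transforms to pass from Laurent coefficients to expansions of an exponentially damped sum. We then decompose the summand into nested functions on simplicial cones. This is an identity at every point of $\R^m$, so it involves neither the character nor convergence. The statement on Aomoto polylogarithms follows from it directly. The decomposition also splits the damped sum into factors that can be expanded one variable at a time, and this gives the main theorem.

\section{Multiple polylogarithm values and zeta functions of convex cones}

We write $\N=\{0,1,2,\dots\}$. Throughout, $G$ is a subgroup of $\C^\times$ such that $\xi^N\in G$ with $N\geq1$ implies $\xi\in G$. The smallest example is the group $\mu_\infty$ of all roots of unity. We put $K=\Q(G)$.

\begin{definition}
\begin{enumerate}
\item
For $p\in\Z^r$ and $\xi\in G^r$ with all $|\xi_i|\leq1$, we put
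$$
L(p,\xi;t)=\sum_{a_1,\dots,a_r\geq1}
\frac{\xi_1^{a_1}\cdots\xi_r^{a_r}\,t^{T_r}}{T_1^{p_1}\cdots T_r^{p_r}},
\qquad T_i=a_1+\dots+a_i,\quad |t|<1 .
$$
Its weight is $\sum_i\max(p_i,0)$ and its depth is $r$. For $r=0$ we put $L=1$.
\item
We call $(p,\xi)$ admissible if $r=0$, or if all $p_i\geq1$ and $(p_r,\xi_r)\neq(1,1)$. In this case $\zeta(p,\xi)=\lim_{t\to1^-}L(p,\xi;t)$ exists.
\item
We denote by $\cZ_G^{w,d}$ the $K$-linear span of the admissible $\zeta(p,\xi)$ of weight at most $w$ and depth at most $d$. It is zero if $w<0$ or $d<0$. The union of these spaces is denoted by $\cZ_G$.
\end{enumerate}
\end{definition}

For $G=\mu_\infty$ we have $K=\Q^{ab}$, and the $\zeta(p,\xi)$ are the cyclotomic multiple zeta values of \cite{T}, together with the empty value $1$.

\begin{definition}\label{data}
Let $C\subset\R^m$ be a closed $m$-dimensional cone generated by finitely many rational vectors. Let $l_1,\dots,l_n$ be rational linear forms that are positive on $C^0$ and whose sum is positive on $C-\{0\}$. Let $\chi:\Z^m\to G$ be a homomorphism with $|\chi|\leq1$ on $C\cap\Z^m$. We define $Z_C$ by the series in the introduction.
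\end{definition}

There is a constant $c>0$ with $l_i(x)\geq c$ and $\max_il_i(x)\geq c|x|$ on $C^0\cap\Z^m$. Hence the series converges when all real parts are large. Lemma \ref{continuation} continues it meromorphically to $\C^n$. For $k\in\Z^n$, the poles of $Z_C(k+s)$ lie on the hyperplanes
\begin{equation}\label{polar}
\sum_{i\in J}s_i=\nu\qquad(J\neq\emptyset,\ \nu\in\Z).
\end{equation}
None of these meets the torus $|s_i|=3^{-i}$ $(1\leq i\leq n)$. On this torus we have a Laurent expansion
\begin{equation}\label{laurent}
\Gamma(1+s_1)\cdots\Gamma(1+s_n)\,Z_C(k+s)
=\sum_{b\in\Z^n}c(k,b)\,s_1^{-b_1}\cdots s_n^{-b_n}.
\end{equation}
It is the expansion obtained by expanding first in $s_n$, then in $s_{n-1}$, and so on. The forms may be numbered in any order. We can now state the main theorem.

\begin{theorem}\label{main}
Let $k\in\Z^n$ be arbitrary and put $w=\sum_i\max(k_i,0)$. For every $b\in\N^n$, with $|b|=b_1+\dots+b_n$, we have
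$$
c(k,b)\in\cZ_G^{\,w-|b|,\;m-|b|}.
$$
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item
If $Z_C$ is holomorphic at $k\in\Z^n$, then $Z_C(k)\in\cZ_G^{w,m}$.
\item
Let $h$ be a rational linear form that is positive on $C-\{0\}$. If the limit
$$
\lim_{T\to\infty}\ \sum_{x\in C^0\cap\Z^m,\ h(x)\leq T}
\frac{\chi(x)}{l_1(x)^{k_1}\cdots l_n(x)^{k_n}}
$$
exists, then it belongs to $\cZ_G^{w,m}$.
\item
For $b\in\N^n$, the coefficient of $s_1^{-b_1}\cdots s_n^{-b_n}$ in $Z_C(k+s)$ itself belongs to $\cZ_G[\gamma]$, where $\gamma$ is Euler's constant.
\item
Let $\alpha_1,\dots,\alpha_r$ be rational numbers outside the open interval $(0,1)$, with $\alpha_1\neq0$ and $\alpha_r\neq1$. Then
$$
\int_{0<t_1<\dots<t_r<1}\frac{dt_1}{t_1-\alpha_1}\cdots\frac{dt_r}{t_r-\alpha_r}
\in\cZ_{\mu_\infty}^{r,r}.
$$
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item
The theorem of \cite{T} is the absolutely convergent case of Corollary \ref{cor} (2), with $G=\mu_\infty$ and $k=(1,\dots,1)$. Absolute convergence then forces our condition on $l_1+\dots+l_n$. A cone of smaller dimension is treated inside its linear span.
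\item
One should not expect the theorem for the other coefficients of \eqref{laurent}, or for constant terms along arbitrary lines. The coefficient of $s$ in $\zeta(2+s)$ is $\zeta'(2)$. The constant term of $\zeta(1+s_1)\zeta(1+s_2)$ along $s_1=s_2$ contains the first Stieltjes constant.
\end{enumerate}
\end{remark}

\section{First reduction and Mellin transforms}

In this section we fix $k$ and $b\in\N^n$, and we express $c(k,b)$ through a damped sum. We write $\langle\epsilon,x\rangle=\sum_i\epsilon_il_i(x)$. For $0\leq j\leq n$ and $\epsilon_1,\dots,\epsilon_j>0$, we put
$$
Y_j=\sum_{x\in C^0\cap\Z^m}\frac{\chi(x)}{l_1(x)^{k_1}\cdots l_n(x)^{k_n}}
\prod_{i\leq j}e^{-\epsilon_il_i(x)}\prod_{i>j}\frac{\Gamma(1+s_i)}{l_i(x)^{s_i}} .
$$
This converges when $s_{j+1},\dots,s_n$ have large real parts. The function $Y_0$ is the left side of \eqref{laurent}. The next proof uses Shintani's division into sectors \cite{S}.

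\begin{lemma}\label{continuation}
The function $Y_j$ continues meromorphically in $(s_{j+1},\dots,s_n)$, with poles only on hyperplanes \eqref{polar}. Suppose that $j\geq1$, that $\epsilon_1,\dots,\epsilon_{j-1}$ are fixed, and that $s$ stays in a compact set avoiding these hyperplanes. Then $Y_j=O(\epsilon_j^{-B}e^{-c\epsilon_j})$ on $0<\epsilon_j<\infty$ for some $B,c>0$.
\end{lemma}

\begin{proof}
A triangulation of $C$ writes $C^0\cap\Z^m$ as a finite disjoint union of sets $u_0+\N g_1+\dots+\N g_e$. Here $u_0\in C^0$, and the $g_\nu\in C\cap\Z^m$ are linearly independent. We treat one such set. Let $g_1,\dots,g_d$ be the generators on which $l_1,\dots,l_j$ all vanish, and put $U=u_0+\N g_{d+1}+\dots+\N g_e$. If $j=0$, then $U$ is a point. If $j\geq1$, then $l_1(u)+\dots+l_j(u)\geq c|u|$ on $U$. For $u\in U$ we put
$$
z(u,s)=\sum_{a\in\N^d}\prod_{\nu\leq d}\chi(g_\nu)^{a_\nu}
\prod_{i>j}l_i(u+a_1g_1+\dots+a_dg_d)^{-k_i-s_i}.
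$$

We claim that on any compact set, after multiplication by a product of equations of hyperplanes \eqref{polar} that does not depend on $u$, this function continues holomorphically and is $O(|u|^B)$. The claim implies the lemma. Indeed, the contribution of our set to $Y_j$ is then dominated by a sum
$$
\sum_{u\in U}|u|^{B'}e^{-\epsilon_1l_1(u)-\dots-\epsilon_jl_j(u)},
$$
and $l_j(u)\geq c$ when $j\geq1$.

For $j=n$ we have $d=0$ and $z=1$. For $j<n$, with $\epsilon=(0,\dots,0,\epsilon_{j+1},\dots,\epsilon_n)$ as the variable of integration, we have
$$
z(u,s)\prod_{i>j}\Gamma(k_i+s_i)=
\int_{\R_{>0}^{n-j}}
\frac{e^{-\langle\epsilon,u\rangle}}{\prod_{\nu\leq d}(1-\chi(g_\nu)e^{-\langle\epsilon,g_\nu\rangle})}
\prod_{i>j}\epsilon_i^{k_i+s_i-1}\,d\epsilon_i .
$$
We divide the domain according to the order of the $\epsilon_i$. By symmetry it suffices to consider $\epsilon_{j+1}>\dots>\epsilon_n$, where we substitute $\epsilon_i=t_{j+1}\cdots t_i$.

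Each $\langle\epsilon,g_\nu\rangle$ becomes a monomial times a polynomial in $t_{j+2},\dots,t_n$ that is positive on the closed unit cube. For $|\xi|\leq1$, the function $y/(1-\xi e^{-y})$ is smooth on $[0,\infty)$ and its derivatives grow at most polynomially. Also $\langle\epsilon,u\rangle\geq ct_{j+1}$. Hence the integral over the sector has the form
$$
\int_{[0,\infty)\times[0,1]^{n-j-1}}\psi_u(t)\prod_{i>j}t_i^{s_i+\dots+s_n+d_i}\,dt_i ,
$$
with integers $d_i$ independent of $u$. The function $\psi_u$ is smooth, and each of its derivatives is $O(|u|^Be^{-c't_{j+1}})$, where $B$ depends on the order of the derivative. Repeated integration by parts in each $t_i$ proves the claim.
\end{proof}

Let $P_j(\epsilon_1,\dots,\epsilon_j)$ be the coefficient of $\prod_{i>j}s_i^{-b_i}$ in the expansion of $Y_j$ on the torus $|s_i|=3^{-i}$ $(i>j)$. Then
\begin{equation}\label{ends}
P_n=\sum_{x\in C^0\cap\Z^m}\frac{\chi(x)e^{-\langle\epsilon,x\rangle}}{l_1(x)^{k_1}\cdots l_n(x)^{k_n}},
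\qquad P_0=c(k,b).
\end{equation}

\begin{proposition}\label{mellin}
Let $j\geq1$ and fix $\epsilon_1,\dots,\epsilon_{j-1}$. Suppose that for small $\epsilon_j$ the function $P_j$ is a finite sum $\sum_\beta f_\beta(\epsilon_j)\log^\beta\epsilon_j$, with each $f_\beta$ meromorphic at $0$. Then $P_{j-1}$ is $(-1)^{b_j}b_j!$ times the constant term of $f_{b_j}$.
\end{proposition}

\begin{proof}
Let $R(s_j)$ be the coefficient of $\prod_{i>j}s_i^{-b_i}$ in $Y_{j-1}$, given by the integral over the torus $|s_i|=3^{-i}$ $(i>j)$. It is holomorphic on the connected set $\operatorname{dist}(s_j,\Z)>3^{-j}/2$. This set contains the circle $|s_j|=3^{-j}$, and $P_{j-1}$ is the coefficient of $s_j^{-b_j}$ in $R$ on that circle.

In the domain of convergence we have
$$
Y_{j-1}=s_j\int_0^\infty Y_j\,\epsilon_j^{s_j-1}d\epsilon_j .
$$
By Lemma \ref{continuation}, this identity continues along any compact path in $(s_{j+1},\dots,s_n)$ that avoids the hyperplanes \eqref{polar}, provided $\operatorname{Re}s_j$ is large. Integration over the torus gives
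\begin{equation}\label{R}
R(s)=s\int_0^\infty P_j\,\epsilon_j^{s-1}d\epsilon_j\qquad(\operatorname{Re}s\gg0).
\end{equation}
We split the integral at a small $\delta>0$. The part over $[\delta,\infty)$ is entire. On $(0,\delta]$ we integrate the convergent expansion term by term. The term $\epsilon_j^a\log^\beta\epsilon_j$ contributes $(-1)^\beta\beta!\,(s+a)^{-\beta-1}$ plus an entire function. Thus $R$ is meromorphic on $\C$, with poles only at integers, and its coefficient of $s^{-b_j}$ at $0$ is as stated.
\end{proof}

\section{The second reduction, decomposition by chains}

In this section $C$ is an $m$-dimensional rational cone that contains no line. Let $\cA$ be a finite set of rational linear forms that contains an equation of each facet of $C$.

A flat is an intersection of kernels of elements of $\cA$, the whole space included. A cell is a maximal set on which every element of $\cA$ has constant sign. Each face of $C$ is a union of cells and spans a flat. Since $\cA$ spans the dual space, each flat is spanned by the one-dimensional flats in it.

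We also fix rational linear forms $h_0,\dots,h_q$ that are nonnegative on $C$ and whose sum is positive on $C-\{0\}$. They need not belong to $\cA$. Let $C_j$ be the face of $C$ on which all $h_i$ with $i<j$ vanish, and let $V_j$ be its span. Thus $V_0=\R^m$ and $V_{q+1}=0$.

\begin{definition}
\begin{enumerate}
\item
A vector $v$ has index $j$ if it spans a flat, lies in $V_j$, and satisfies $h_j(v)=1$. There are finitely many such vectors, and they are rational.
\item
A chain is a linearly independent sequence $v_1,\dots,v_r$ of vectors with indices $j_1\geq\dots\geq j_r$.
\item
The chain function with exponents $p\in\N^r$ is given by
$$
F(a_1v_1+\dots+a_rv_r)=S_1^{-p_1}\cdots S_r^{-p_r},\qquad
S_i=\sum_{i'\leq i,\ j_{i'}=j_i}a_{i'},
$$
when all $a_i>0$, and by $F=0$ at every other point of $\R^m$. Its weight is $p_1+\dots+p_r$. For $r=0$ it is the indicator function of the origin.
\end{enumerate}
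\end{definition}

The next proposition is a pointwise form of the generation of the tensor square of the Steinberg module by polylogarithmic elements \cite{CRR}. The proof alternates two steps. One lowers the weight, as the differential equations of \cite{T} do. The other recovers a step function from its jumps, as in \cite{VG}.

\begin{proposition}\label{decomposition}
Let $W$ be a flat and $\lambda_1,\dots,\lambda_w\in\cA$, with repetitions allowed. Let $\phi:\R^m\to\Q$ be constant on cells, zero outside $C\cap W$, and zero wherever $\lambda_1\cdots\lambda_w=0$. Put $f=\phi/(\lambda_1\cdots\lambda_w)$, with $f=0$ where $\phi=0$.
\begin{enumerate}
\item
The function $f$ is a $\Q$-linear combination of chain functions of weight $w$ whose vectors lie in $W$.
\item
If the $\lambda_i$ span $W^*$, all exponents can be taken positive.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\dim W+w$. If $W=0$, then either $w=0$ or $\phi=0$, and the assertions are clear.

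Suppose $W\neq0$. Let $j$ be the largest integer with $W\subset V_j$, and put $h=h_j$. Every vector in $W$ that has an index has index at least $j$. We prove the following together with (1) and (2).
\begin{enumerate}
\item[(3)]
If the $\lambda_i$ and $h$ together span $W^*$, all exponents can be taken positive, except possibly the exponent of a last vector $v_r$ of index $j$.
\end{enumerate}

\noindent
(I) The case where $h=\sum_ic_i\lambda_i$ on $W$, with $c_i\in\Q$.

Let $\phi_0$ be the restriction of $\phi$ to $C_{j+1}$, extended by zero, and put $\phi_+=\phi-\phi_0$. Both functions are constant on cells. The induction hypothesis applies to $\phi_0$ on the smaller flat $W\cap V_{j+1}$.

We have $h>0$ wherever $\phi_+\neq0$. Therefore
$$
\frac{\phi_+}{\lambda_1\cdots\lambda_w}
=\frac{1_{h>0}}{h}\sum_ic_i\,\frac{\phi_+}{\prod_{i'\neq i}\lambda_{i'}} .
$$
By induction, each term of the sum is a combination of chain functions $F$ of weight $w-1$ with vectors in $W$. If $F$ has no vector of index $j$, then $h=0$ on its support and $F$ drops out. Otherwise $h=S_r$ on its support, and division by $h$ raises $p_r$ by one. This proves (1).

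Suppose that the $\lambda_i$ span $W^*$. For $c_i\neq0$, the forms $\lambda_{i'}$ $(i'\neq i)$ and $h$ span $W^*$. So (3) applies to the $i$-th term, and after division by $h$ all exponents are positive. This proves (2). In the present case the hypothesis of (3) implies that of (2).

\medskip\noindent
(II) The case where $h$ is not in the span of the $\lambda_i$ on $W$.

The form $h$ is not zero on the flat $W\cap\bigcap_i\ker\lambda_i$. Hence this flat contains a vector $v$ of index $j$. We put
$$
\phi^\pm(x)=\lim_{a\to0^+}\phi(x\pm av).
$$
These functions are constant on cells and zero outside $C\cap W$. They are zero where $\lambda_1\cdots\lambda_w=0$, because all $\lambda_i(v)=0$.

The function $a\mapsto\phi(x+av)$ is a step function. It vanishes for $a\ll0$, since $h\geq0$ on $C$. Summing its jumps gives
\begin{equation}\label{jumps}
\phi(x)=(\phi-\phi^-)(x)+\sum_{a>0}(\phi^+-\phi^-)(x-av),
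\end{equation}
where the sum over real $a$ has finitely many nonzero terms.

Both $\phi-\phi^-$ and $\phi^+-\phi^-$ vanish at $x$ unless some $l\in\cA$ has $l(x)=0$ and $l(v)\neq0$. We assign each cell in their supports to one such $l$. In this way both become sums of functions $\phi'$, constant on cells and supported on flats $W'=W\cap\ker l$ that do not contain $v$. By induction, each $\phi'/(\lambda_1\cdots\lambda_w)$ is a combination of chain functions $F$ of weight $w$ with vectors $v_1,\dots,v_r$ in $W'$.

Now divide \eqref{jumps} by $\lambda_1\cdots\lambda_w$, which is invariant under translation by $v$. The first term is already a combination of chain functions. The second is a combination of functions $\sum_{a>0}F(x-av)$. Such a function is the chain function of $v_1,\dots,v_r,v$ with exponents $(p_1,\dots,p_r,0)$. This proves (1).

The hypothesis of (2) cannot hold in this case. Under the hypothesis of (3), the common kernel of the $\lambda_i$ in $W$ is $\R v$. So the $\lambda_i$ span the dual of each $W'$, and (2) for $W'$ gives (3) for $W$.
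\end{proof}

\section{Lattice Aomoto polylogarithms}

We recall the setting of \cite[\S1.1]{CRR}. For a basis $u=(u_1,\dots,u_m)$ of $\Q^m$, let $u^1,\dots,u^m$ be the dual basis and let $C(u)$ be the open cone spanned by $u$. The Steinberg module $\St$ is the span, in the vector space with the complete flags of $\Q^m$ as a basis, of the elements
$$
[u]=\sum_{\pi\in S_m}\sgn(\pi)\,
\big(\langle u_{\pi(1)}\rangle\subset\langle u_{\pi(1)},u_{\pi(2)}\rangle\subset\cdots\big).
$$

\begin{definition}
For bases $v,u$ and positive integers $p=(p_1,\dots,p_m)$, the lattice Aomoto polylogarithm is the series
$$
A_p(v,u)=\frac{\sgn\det v}{\det u}\sum_{x\in C(v)\cap\Z^m}
\frac{z^x}{u^1(x)^{p_1}\cdots u^m(x)^{p_m}}
$$
in $z=(z_1,\dots,z_m)$, where terms with a vanishing denominator are omitted. We attach to it the element
$$
\tau_p(v,u)=[v]\otimes[u]\otimes\prod_{i=1}^m\frac{u_i^{p_i-1}}{(p_i-1)!}
\in\St\otimes\St\otimes\operatorname{Sym}(\Q^m).
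$$
\end{definition}

We write
$$
\Li_p(y_1,\dots,y_r)=\sum_{0<\mu_1<\dots<\mu_r}\prod_i y_i^{\mu_i}\mu_i^{-p_i}.
$$
Let $u_1,\dots,u_r\in\Z^m$ be linearly independent. Let $N$ be a positive multiple of the index of $\sum_i\Z u_i$ in $\Z^m\cap\sum_i\Q u_i$. Summation over the roots of unity gives
\begin{equation}\label{push}
N^{|p|-m}\sum_{y_1^N=z_1,\dots,y_m^N=z_m}\Li_p(y^{u_1},\dots,y^{u_r})
=\sum_{\substack{x=\sum\mu_iu_i\in\Z^m\\0<\mu_1<\dots<\mu_r}}
\frac{z^x}{\mu_1^{p_1}\cdots\mu_r^{p_r}} ,
\end{equation}
where the $\mu_i$ on the right are rational. We call \eqref{push} a pushforward of weight $|p|$ and depth $r$.

For $r=m$, the pushforward divided by $|\det u|$ is $A_p(u^+,u)$, where $u_i^+=u_i+\dots+u_m$. The truncated symbol map of \cite{CRR} sends this normalized pushforward to $\tau_p(u^+,u)$. The authors of \cite{CRR} expect that every $A_p(v,u)$ is a linear combination of pushforwards, and they conjecture that its top depth part has truncated symbol $\tau_p(v,u)$. Both statements hold.

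\begin{theorem}\label{aomoto}
\begin{enumerate}
\item
The series $A_p(v,u)$ is a $\Q$-linear combination of pushforwards of weight $|p|$ and depth at most $m$.
\item
For every expression
$$
A_p(v,u)=\sum_\alpha c_\alpha A_{p_\alpha}(u_\alpha^+,u_\alpha)
+(\text{pushforwards of depth less than }m),
$$
we have $\tau_p(v,u)=\sum_\alpha c_\alpha\tau_{p_\alpha}(u_\alpha^+,u_\alpha)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We apply Proposition \ref{decomposition} to the closure of $C(v)$, with $\cA=\{v^i\}\cup\{u^i\}$, $q=0$ and $h_0=v^1+\dots+v^m$. It expresses the coefficient of $z^x$ in $A_p(v,u)$ through chain functions of weight $|p|$ with positive exponents. All their vectors have index $0$.

For such a chain $e_1,\dots,e_r$, put $e_{r+1}=0$. The points of its support are
$$
x=\sum_iS_i(e_i-e_{i+1}),\qquad 0<S_1<\dots<S_r .
$$
After we clear the denominators of the vectors $e_i-e_{i+1}$ by a common factor, the generating series of the chain function is a rational multiple of \eqref{push}. All these series converge near the points where $|z^x|=e^{-h_0(x)}$.

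(2) We use iterated jumps, and iterated residues as in \cite{BV}. Let $F$ be the flag of a rational basis $f_1,\dots,f_m$ of determinant $1$. For a basis $u$, let $i(j)$ be the least $i$ with $u^j(f_i)\neq0$. Let $\kappa_F(u)$ be the sign of $j\mapsto i(j)$ if this map is a permutation, and $0$ otherwise. Then $\kappa_F(u)$ is the coefficient of $F$ in $[u]$. For small $\theta>0$ and any linear form $y$, we have
\begin{gather}
\label{jumpsum}
\sum_{\eta\in\{\pm1\}^m}\eta_1\cdots\eta_m\,1_{C(u)}\Big(\sum_i\eta_i\theta^if_i\Big)
=\kappa_F(u)\sgn\det u,\\
\label{residue}
\frac1{(2\pi\sqrt{-1})^m}\int_{|t_i|=\theta^i}
\frac{e^{y(x)}\,dt_1\cdots dt_m}{\prod_ju^j(x)^{p_j}}
=\kappa_F(u)\det u\prod_j\frac{y(u_j)^{p_j-1}}{(p_j-1)!},
\end{gather}
where $x=\sum_it_if_i$.

Indeed, in \eqref{jumpsum} the sign of $u^j$ is that of $\eta_{i(j)}u^j(f_{i(j)})$. If some $i$ is not of the form $i(j)$, the sum over $\eta_i$ cancels. Otherwise exactly one $\eta$ contributes, and the matrix $(u^j(f_i))$ is triangular up to a permutation and has determinant $1/\det u$. In \eqref{residue}, the form $u^j$ has winding number one in $t_{i(j)}$ and zero in the other variables. So, in the coordinates $u^j$, the torus is homologous in $(\C^\times)^m$ to $\kappa_F(u)$ times the standard torus.

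Now take a finite rational arrangement that contains all the walls and poles in the given expression, and the supports of the terms of smaller depth. The lattice points of an open chamber are Zariski dense. So on each chamber the expression gives an identity of rational functions, to which the terms of smaller depth contribute nothing.

Let $E$ and $F$ be two flags. We take the signed sum \eqref{jumpsum} of these identities over the chambers determined by $E$, and then apply the integral \eqref{residue} for $F$. This operation sends the coefficient function of $A_p(v,u)$ to
$$
\kappa_E(v)\,\kappa_F(u)\prod_j\frac{y(u_j)^{p_j-1}}{(p_j-1)!},
$$
which is the $(E,F)$-component of $\tau_p(v,u)$ evaluated at $y$. Since $E$, $F$ and $y$ are arbitrary, we get (2).
\end{proof}

\section{Expansion of multiple polylogarithms at $t=1$}

If all $p_i\geq1$, then $L(p,\xi;t)$ is an iterated integral from $0$ to $t$ of the forms $dt/t$ and $\xi_i\,dt/(1-\xi_it)$. The shuffle product adds weights and depths and preserves admissibility. Hence
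$$
\cZ_G^{w,d}\,\cZ_G^{w',d'}\subset\cZ_G^{w+w',d+d'} .
$$
For an integer $D\geq1$, we also have
$$
\log D=-\sum_{\xi^D=1,\ \xi\neq1}\zeta((1),(\xi))\in\cZ_G^{1,1}.
$$

\begin{definition}
Let $\cE^{w,d}$ be the space of functions of small $\epsilon>0$ of the form $\sum_\beta f_\beta(\epsilon)\log^\beta\epsilon$, where $f_\beta$ is meromorphic at $0$ and its Laurent coefficients lie in $\cZ_G^{w-\beta,d-\beta}$.
\end{definition}

By the two facts above, $\cE^{w,d}\cE^{w',d'}\subset\cE^{w+w',d+d'}$, and $\cE^{w,d}$ is stable under $\epsilon\mapsto\epsilon/D$. It is also stable under differentiation.

\begin{lemma}\label{expansion}
If $L(p,\xi;t)$ has weight $w$ and depth $r$, with $p\in\Z^r$ arbitrary, then $L(p,\xi;e^{-\epsilon/D})\in\cE^{w,r}$.
\end{lemma}

\begin{proof}
We may take $D=1$. With $t=e^{-\epsilon}$ and $\xi'=(\xi_1,\dots,\xi_{r-1})$, we have
\begin{equation}\label{ode}
\begin{aligned}
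-\frac{d}{d\epsilon}L((p_1,\dots,p_r),\xi;t)&=L((p_1,\dots,p_r-1),\xi;t),\\
L((p_1,\dots,p_{r-1},0),\xi;t)&=\frac{\xi_r}{e^\epsilon-\xi_r}\,L((p_1,\dots,p_{r-1}),\xi';t).
\end{aligned}
\end{equation}

\noindent
Step 1. Suppose that all $p_i\geq1$. We prove the lemma, with holomorphic $f_\beta$, by induction on $w$. The case $w=0$ is clear.

If $(p,\xi)$ is admissible, then \eqref{ode} shows that $dL/d\epsilon$ lies in $\cE^{w-1,r}$ and has holomorphic $f_\beta$. We integrate from $\epsilon=0$. The constant of integration is $\zeta(p,\xi)$.

Otherwise we use the shuffle regularization of \cite{IKZ}. Suppose that the sequence of pairs $(p_i,\xi_i)$ ends with exactly $\nu\geq1$ pairs $(1,1)$, and let $L'$ be obtained by deleting the last pair. By the shuffle product, $-\log(1-t)\,L'$ is $\nu L$ plus a sum of series of weight $w$ and depth $r$, with positive exponents, that end with fewer than $\nu$ such pairs. The function $\log(1-e^{-\epsilon})-\log\epsilon$ is holomorphic with rational Taylor coefficients. Induction on $\nu$ finishes this step.

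\medskip\noindent
Step 2. Suppose that $p_1,\dots,p_{r-1}\geq1$ and $p_r\leq0$. Then the lemma follows from Step 1 and \eqref{ode}.

\medskip\noindent
Step 3. Suppose that $p_i\leq0$ for some $i<r$. Put $\eta=\xi_i/\xi_{i+1}$, and choose $Q\in K[X]$ with $\eta Q(X+1)-Q(X)=X^{-p_i}$. With $T_0=0$ and $a=T_{i+1}-T_{i-1}\geq1$, we have
$$
\sum_{T_{i-1}<T<T_{i+1}}\xi_i^{T-T_{i-1}}\xi_{i+1}^{T_{i+1}-T}\,T^{-p_i}
=\xi_i^aQ(T_{i+1})-\eta\,\xi_{i+1}^aQ(T_{i-1}+1).
$$
Hence $L$ is a $K$-linear combination of series of depth $r-1$ and weight at most $w$. We conclude by induction on $r$.
\end{proof}

\section{Proof of the main theorem}

We return to the data of Definition \ref{data}. Let $\rho$ be the real linear form with $|\chi(x)|=e^{-\rho(x)}$. It is nonnegative on $C$. Let $\cA$ consist of $l_1,\dots,l_n$ and equations of the facets of $C$.

The real linear forms that have the same sign as $\rho$ at every vector of every one-dimensional flat make up a nonempty set defined by rational linear equations and strict inequalities. We choose a rational form $h_0$ in this set. It is nonnegative on $C$, since the edges of $C$ span flats. We put $h_j=l_j$ for $1\leq j\leq n$.

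A vector $v$ of index $0$ has $\rho(v)>0$. A vector $v$ of index $j\geq1$ has
$$
\rho(v)=0,\qquad\langle\epsilon,v\rangle=\epsilon_j+\sum_{i>j}\epsilon_il_i(v).
$$
For a small $\theta>0$, let $\Omega_j\subset\R^n$ be defined by
$$
0<\epsilon_1<\theta,\qquad0<\epsilon_i<\theta\epsilon_{i-1}\quad(2\leq i\leq j),\qquad
\epsilon_{j+1}=\dots=\epsilon_n=0,
$$
and put $\Omega_0=\{0\}$. We take $\theta$ so small that $\rho(v)+\langle\epsilon,v\rangle>0$ on $\Omega_j$ for every $j$ and every $v$ of index at most $j$.

\begin{definition}
Let $v_1,\dots,v_r$ be vectors of index $j$, let $D\geq1$ be an integer and $p\in\Z^r$, and let $\xi_i\in G$ satisfy $|\xi_i|=e^{-\rho(v_i)/D}$. The series
$$
B(\epsilon)=\sum_{a_1,\dots,a_r\geq1}
\frac{\prod_i(\xi_ie^{-\langle\epsilon,v_i\rangle/D})^{a_i}}{T_1^{p_1}\cdots T_r^{p_r}}
$$
is called a block of index $j$. Its weight and depth are those of $L(p,\xi;t)$. The empty block is $1$.
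\end{definition}

A block $B$ of index $j$ has the following properties.
\begin{enumerate}
\item[(a)]
It is holomorphic near every point of $\Omega_{j'}$, for $j'\geq j$.
\item[(b)]
Each partial derivative of $B$ is a $\Q$-linear combination of blocks of index $j$, of no greater weight or depth. This is because differentiation multiplies the summand by a rational linear form in the $T_i$.
\item[(c)]
If $j\geq1$, then $B=L(p,\xi;e^{-\epsilon_j/D})$ on $\Omega_j$.
\end{enumerate}

\begin{proposition}\label{blocks}
Let $0\leq j\leq n$ and $\beta=b_{j+1}+\dots+b_n$. On $\Omega_j$, the function $P_j$ is a finite sum of terms $c\,B_0\cdots B_j$. Here $B_i$ is a block of index $i$, and $c\in\cZ_G^{w',d'}$ with
$$
w'+\sum_i\operatorname{weight}(B_i)\leq w-\beta,\qquad
d'+\sum_i\operatorname{depth}(B_i)\leq m-\beta .
$$
\end{proposition}

\begin{proof}
We use descending induction on $j$. For $j=n$, Proposition \ref{decomposition} writes $1_{C^0}/\prod_{k_i>0}l_i^{k_i}$ as a combination of chain functions of weight $w$. We insert this in \eqref{ends}. On $\Omega_n$, the sum attached to each chain converges absolutely.

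Consider one chain $v_1,\dots,v_r$, where $r\leq m$. Put $\Lambda=\Z^m\cap\sum_i\Q v_i$, and choose $D$ with $\Lambda\subset\Lambda'=\sum_i\Z v_i/D$. As in \cite[Lemma 3.1]{T}, the function on $\Lambda'$ that is $\chi$ on $\Lambda$ and $0$ elsewhere is the mean of the extensions $\chi'$ of $\chi|_\Lambda$ to $\Lambda'$. These extensions take values in $G$, and $|\chi'(x)|=e^{-\rho(x)}$.

We write $x=\sum_ia_iv_i/D$ and group the $a_i$ according to the index of $v_i$. The numbers $DS_i$ are the partial sums within the groups. The remaining factor $\prod_{k_i<0}l_i(x)^{-k_i}$ is a rational polynomial in these partial sums, so it only lowers exponents. Hence the sum over $x$ is a $\Q$-linear combination of products $B_0\cdots B_n$ of total weight at most $w$ and total depth $r$.

Now assume the assertion for some $j\geq1$, and fix a point of $\Omega_{j-1}$. Consider a term $c\,B_0\cdots B_j$ as a function of $\epsilon_j$. By (c) and Lemma \ref{expansion}, $B_j$ lies in $\cE^{w_j,d_j}$, where $w_j$ and $d_j$ are its weight and depth. By (a), the product $B_0\cdots B_{j-1}$ is holomorphic at $\epsilon_j=0$. So Proposition \ref{mellin} applies.

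The coefficient of $\epsilon_j^0\log^{b_j}\epsilon_j$ in $B_0\cdots B_j$ is a finite sum of elements of $\cZ_G^{w_j-b_j,d_j-b_j}$ multiplied by Taylor coefficients of $B_0\cdots B_{j-1}$. By (b), these Taylor coefficients are $\Q$-linear combinations of products of blocks of indices $0,\dots,j-1$, of no greater weight or depth. This gives the assertion for $j-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{ends} and Proposition \ref{blocks} with $j=0$, the number $c(k,b)$ is a sum of terms $c\,B_0(0)$. Here $B_0(0)=L(p,\xi;1)$ with all $|\xi_i|<1$. The function $L(p,\xi;e^{-\epsilon})$ is holomorphic at $\epsilon=0$. By Lemma \ref{expansion}, its value there lies in $\cZ_G^{w_0,d_0}$, where $w_0$ and $d_0$ are the weight and depth of $B_0$. The inequalities in Proposition \ref{blocks} give the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Every hyperplane \eqref{polar} that meets the polydisc $|s_i|\leq3^{-i}$ passes through the origin. If $Z_C$ is holomorphic at $k$, none of these hyperplanes is a pole. Then \eqref{laurent} is a Taylor series, and $Z_C(k)=c(k,0)$.

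(3) The Taylor coefficients of $1/\Gamma(1+s)$ are rational polynomials in $\gamma,\zeta(2),\zeta(3),\dots$. So the coefficient in question is a linear combination, over $\cZ_G[\gamma]$, of the $c(k,b')$ with $b'_i\geq b_i$ for all $i$. By Theorem \ref{main}, only finitely many of these are nonzero.

For (2) and (4), suppose that $l_1$ is positive on $C-\{0\}$ and that $b_2=\dots=b_n=0$. When $\operatorname{Re}s_1$ is large, the series $Y_0$ converges on the whole polydisc in the other variables. Hence the function \eqref{R} for $j=1$ is
\begin{equation}\label{dirichlet}
R(s)=\Gamma(1+s)\sum_{x\in C^0\cap\Z^m}
\frac{\chi(x)}{l_1(x)^{k_1+s}\,l_2(x)^{k_2}\cdots l_n(x)^{k_n}} .
\end{equation}
Its coefficient of $s^{-b_1}$ at $0$ is $c(k,b)$.

(2) We use the forms $h,l_1,\dots,l_n$ with exponents $0,k_1,\dots,k_n$. The Dirichlet series in \eqref{dirichlet}, arranged by the values of $h$, converges at $s=0$. By Abel's theorem, $R(s)$ tends to its sum as $s\to0^+$. So this sum is the constant term of $R$, and Theorem \ref{main} applies.

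(4) We take the cone $0\leq x_1\leq\dots\leq x_r\leq x_0$, the forms $x_0$ and $|x_i-\alpha_ix_0|$, the exponents $k=(1,\dots,1)$, and $\chi=1$. The absolute values are linear on the cone. Then $R(s)=\Gamma(1+s)\sum_{T\geq1}I_TT^{-1-s}$, where
$$
I_T=T^{-r}\sum_{0<x_1<\dots<x_r<T}\ \prod_i\frac1{|x_i/T-\alpha_i|}.
$$
The cubes of side $1/T$ centered at the points $x/T$ lie in the closed simplex, and $|t_i-\alpha_i|\leq\frac32|x_i/T-\alpha_i|$ on them. By dominated convergence, $I_T$ tends to the absolute value $I$ of the integral. Therefore $R$ has a simple pole at $0$ with residue $I$. Theorem \ref{main}, with $w=m=r+1$ and $b=(1,0,\dots,0)$, gives $I\in\cZ_{\mu_\infty}^{r,r}$.
\end{proof}

Finally we remove the homogeneity of the data.

\begin{theorem}
Let $\Pi\subset\R^m$ be an $m$-dimensional rational polyhedron. Let $l_1,\dots,l_n$ be affine functions with rational coefficients that are positive on the interior $\Pi^0$ and whose sum tends to infinity on $\Pi$. Let $\chi:\Z^m\to G$ be a homomorphism that is bounded on $\Pi\cap\Z^m$. Then Lemma \ref{continuation} and Theorem \ref{main} hold for the series over $\Pi^0\cap\Z^m$.
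\end{theorem}

\begin{proof}
Let $C\subset\R^{1+m}$ be the closed cone over $\{1\}\times\Pi$, and let $x_0$ be the first coordinate. The $l_i$ extend to linear forms that are nonnegative on $C$. Their sum is positive at the nonzero points of $C$ with $x_0=0$.

We extend $\chi$ to $\Z^{1+m}$ so that $|\chi|\leq1$ on $C$. This is possible because either $|\chi|=1$, or $G$ has elements of arbitrarily small absolute value. Up to a factor in $G$, our series is the sum over the lattice points of $C^0$ with $x_0=1$.

These points form a finite disjoint union of sets $u_0+\sum_\nu\N g_\nu$ with $x_0(g_\nu)=0$. So the proofs of Lemma \ref{continuation} and Proposition \ref{mellin} apply unchanged.

In Proposition \ref{blocks}, we put the form $h_{-1}=x_0$ in front of $h_0,\dots,h_n$ and restrict the chain functions to $x_0=1$. Only chains with a vector of index $-1$ survive, so at most $m$ vectors have index $\geq0$. The vectors of index $-1$ give one more factor, which is a block with the extra condition $T_r=D$. This factor is a finite sum of exponentials. It is entire in $\epsilon$, its derivatives are sums of the same kind, and its Taylor coefficients at $0$ lie in $K$. We carry it through the induction as a factor of weight and depth zero, and the rest of the proof is the same.
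\end{proof}

\end{document}
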